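\documentclass[11pt, reqno]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\title[Multi-solitons and collisions for CSS]{On Multi-solitons and Inelastic Collisions for the self-dual Chern-Simons-Schr\"odinger Equation}
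\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the self-dual Chern-Simons-Schr\"odinger equation in the plane without any symmetry. We construct solutions that converge, as $t\to-\infty$, to a sum of any number of Jackiw-Pi solitons with finite variance and distinct velocities, and solutions that blow up at prescribed points. We then follow two solitons through a fast collision. Each one is multiplied by an explicit phase, determined by the X-ray transform of the charge density of the other, and this phase does not become small as the speed grows. We deduce that fast head-on collisions are inelastic. A fixed amount of charge leaves any two discs of radius proportional to $t$, so the two solitons never re-emerge.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Covariant formulation}
The model of Jackiw and Pi \cite{JP1,JP2} describes nonrelativistic particles in the plane, each carrying a magnetic flux proportional to its charge. The unknowns are a field $\phi:\R^{1+2}\to\C$ and a real connection $(A_0,A_1,A_2)$. We write $D_\alpha=\partial_\alpha+iA_\alpha$ and $F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha$. At the self-dual coupling the equations are
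\begin{equation}\label{CSS}\tag{CSS}
\left\{\begin{aligned}
D_t\phi&=iD_lD_l\phi+i|\phi|^2\phi,\\
F_{01}&=-\im(\bar\phi D_2\phi),\qquad F_{02}=\im(\bar\phi D_1\phi),\\
F_{12}&=-\tfrac12|\phi|^2.
\end{aligned}\right.
\end{equation}
We work in the Coulomb gauge, in which
\[
A=(A_1,A_2)=A[\phi]:=\frac1{4\pi}\frac{(x_2,-x_1)}{|x|^2}*|\phi|^2,\qquad A_0=\Delta^{-1}\curl\im(\bar\phi D\phi).
\]
The charge $\|\phi\|_{L^2}^2$ is conserved, and so is the energy
\[
E[\phi]=\int\Big(\frac12|D\phi|^2-\frac14|\phi|^4\Big)dx=\frac12\int|D_+\phi|^2dx,\qquad D_+:=D_1+iD_2 .
\]
The equation is $L^2$-critical, and it is invariant under Galilean and pseudoconformal transformations.

Solutions of $D_+Q=0$ are static. Let $z=x_1+ix_2$, and let $f_1,f_2$ be coprime polynomials in $z$ with $N:=\max(\deg f_1,\deg f_2)\ge1$. The \emph{Jackiw-Pi soliton} of degree $N$ attached to them is
\begin{equation}\label{JP}
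Q=\sqrt8\,\frac{f_1'f_2-f_1f_2'}{|f_1|^2+|f_2|^2},\qquad \|Q\|_{L^2}^2=8\pi N .
\end{equation}
Indeed, $\varphi=\log(|f_1|^2+|f_2|^2)$ satisfies $\Delta\varphi=\frac12|Q|^2$. For the connection $A[Q]$ this gives
\begin{equation}\label{hol}
D_+=e^{-\varphi}\partial_+e^{\varphi},\qquad \partial_+:=\partial_1+i\partial_2,
\end{equation}
and $e^\varphi Q$ is holomorphic. For the classification of zero energy states, which we do not use, see \cite{HY,ALN}.

We call $Q$ \emph{localized} if $xQ\in L^2$. This holds exactly when the numerator in \eqref{JP} has degree at most $2N-3$. It forces $N\ge2$ and $|\nabla^kQ|\lesssim\langle x\rangle^{-3-k}$. The class of localized solitons is invariant under translation and scaling, and it contains the equivariant vortices
\[
Q^{(m)}=\sqrt8\,(m+1)\frac{z^m}{1+|z|^{2m+2}},\qquad m\ge1 .
\]
For a profile $f$ and a velocity $v\in\R^2$ we set
\[
f^{[v]}(t,x):=e^{iv\cdot x/2-i|v|^2t/4}f(x-vt).
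\]
Each $Q^{[v]}$ is a traveling wave of \eqref{CSS}.

\subsection{Known results and the multi-soliton problem}
The large data dynamics of \eqref{CSS} has been studied mostly under equivariant symmetry. In that class Liu and Smith \cite{LS} proved scattering below the charge of $Q^{(m)}$. Li and Liu \cite{LL} showed that a non-scattering $H^1$ solution with exactly that charge is the vortex or its pseudoconformal image, up to symmetries; see \cite{Do1,Do2} for further rigidity theorems. Blow-up solutions with larger charge were constructed in \cite{KK,KKO1}. Kim, Kwon and Oh \cite{KKO2} then proved soliton resolution for equivariant data in a weighted space, and found that at most one soliton can appear.

Without symmetry, local well-posedness was studied in \cite{BBS,Huh2,LST,Lim}, scattering of small localized data in \cite{OP}, and the sharp condition for global existence in \cite{At}. These works do not treat solutions that contain several moving solitons. Two questions arise.

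The first is whether such solutions exist. Equivariance excludes them, and it is remarked in \cite{KKO2} that they may exist once the symmetry is dropped. The second is what happens when two solitons meet. The static problem is explicitly solvable, and the closely analogous Calogero-Moser derivative NLS is completely integrable \cite{GL}. It is therefore natural to ask whether Jackiw-Pi solitons survive collisions. The physics literature approached this through the Painlev\'e test \cite{LVW} and through approximate dynamics of slow vortices \cite{HC}. We know of no earlier rigorous result on either question.

\subsection{Main result}
Our first theorem answers the existence question for all localized solitons.

\begin{thm}[Existence of multi-solitons]\label{thmA}
Let $Q_1,\dots,Q_n$ be localized solitons and let $v_1,\dots,v_n\in\R^2$ be distinct. Then \eqref{CSS} has a solution $\phi\in C((-\infty,T];H^1)$, for some $T<0$, such that $x\phi(t)\in L^2$ and
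\[
\lim_{t\to-\infty}\ \inf_{\gamma\in\R^n}\Big\|\phi(t)-\sum_{j=1}^ne^{i\gamma_j}Q_j^{[v_j]}(t)\Big\|_{H^1}=0 .
\]
\end{thm}

The threshold blow-up solution classified in \cite{LL} concentrates all of its charge at one point. Theorem \ref{thmA} gives its counterpart with several points.

\begin{coro}[Blow-up at prescribed points]\label{corA}
Let $x^1,\dots,x^n\in\R^2$ be distinct and let $N_1,\dots,N_n\ge2$ be integers. There is an $H^1$ solution $\psi$ on some interval $(0,t_0]$ with $\|\nabla\psi(t)\|_{L^2}\sim t^{-1}$ and
\[
|\psi(t)|^2\rightharpoonup\sum_{j=1}^n8\pi N_j\,\delta_{x^j}\qquad\text{as }t\downarrow0 .
\]
\end{coro}

The symmetry $\psi\mapsto\bar\psi(-t,x_1,-x_2)$ reverses the direction of time in both statements.

Next fix two localized solitons $Q_1,Q_2$ and take
\[
v_1=(v,0),\qquad v_2=(-v,0),\qquad v\ge1 .
\]
Let $\phi_v$ be the solution constructed in the proof of Theorem \ref{thmA}, extended to its maximal interval $(-\infty,T_+)$. The solitons meet near $t=0$. Define
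\begin{equation}\label{Theta}
\varrho_j(x_2):=\int_\R|Q_j(x_1,x_2)|^2dx_1,\qquad
\Theta_1(x):=-\frac12\int_{-\infty}^{x_2}\varrho_2,\qquad
\Theta_2(x):=\frac12\int_{-\infty}^{x_2}\varrho_1 .
\end{equation}

\begin{thm}[Collision law]\label{thmB}
Let $t_*=v^{-1/4}$. Then $T_+>t_*$ for large $v$, and as $v\to\infty$,
\begin{align}
\inf_{\gamma\in\R^2}\Big\|\phi_v(-t_*)-\sum_{j=1,2}e^{i\gamma_j}Q_j^{[v_j]}(-t_*)\Big\|_{L^2}&\to0,\label{before}\\
\inf_{\gamma\in\R^2}\Big\|\phi_v(t_*)-\sum_{j=1,2}e^{i\gamma_j}(e^{i\Theta_j}Q_j)^{[v_j]}(t_*)\Big\|_{L^2}&\to0.\label{after}
\end{align}
\end{thm}

The phases $\Theta_j$ do not depend on $v$ and are not affine. Hence $e^{i\Theta_j}Q_j$ is not a soliton in any Galilean frame. Our main theorem shows that the solitons do not recover at any later time.

\begin{thm}[Inelasticity]\label{thmC}
Suppose the collision is head-on, that is, $\int x|Q_j|^2dx=0$ for $j=1,2$. There are $v_0,t_1,c>0$, depending only on $Q_1$ and $Q_2$, with the following property. If $v\ge v_0$, then $T_+>t_1$, and
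\begin{equation}\label{inel}
\int_{\{|x-x'|\ge ct,\ |x-x''|\ge ct\}}|\phi_v(t,x)|^2dx\ge c
\end{equation}
for all $t\in[t_1,T_+)$ and all $x',x''\in\R^2$.
\end{thm}

Thus $\phi_v$ does not converge as $t\to+\infty$ to a sum of two solitons, whatever their profiles and trajectories, even if they are allowed to spread at a sublinear rate. Nor can its whole charge collapse onto two points. For low degrees we can also exclude a breakup into more solitons.

\begin{coro}\label{corC}
In the setting of Theorem \ref{thmC}, assume that the degrees satisfy $N_1+N_2\le5$; for instance $Q_1=Q_2=Q^{(1)}$. If $T_+=\infty$, there is no finite family of Jackiw-Pi solitons $\tilde Q_j$, localized or not, and distinct velocities $a_j$ such that
\[
\lim_{t\to+\infty}\inf_\gamma\Big\|\phi_v(t)-\sum_je^{i\gamma_j}\tilde Q_j^{[a_j]}(t)\Big\|_{L^2}=0 .
\]
\end{coro}

\begin{rmk}
Theorems \ref{thmA} and \ref{thmB} need no condition on the centers of the solitons, so they cover every impact parameter. Several questions are left open. We do not treat solitons with an $|x|^{-2}$ tail, and in particular not the soliton of degree one. We do not prove uniqueness in Theorem \ref{thmA}, so the later results concern the solutions that we construct. We do not prove inelasticity for slow or off-center collisions, and we do not identify the final state of $\phi_v$.
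\end{rmk}

It is useful to compare with semilinear equations. For the mass-critical NLS, Merle \cite{Me} constructed multi-solitons and blow-up at several points; see \cite{MM1} for subcritical powers. The solitons there decay exponentially. Polynomial tails, as in \cite{KMR}, usually call for refined approximate solutions and a spectral analysis of the linearized operator. Inelastic collisions were proved by Martel and Merle for the quartic KdV equation \cite{MM2} and for the energy-critical wave equation in dimension five \cite{MM3}, through a small correction term in the approximate solution. For NLS, fast solitons cross with an error that vanishes as the speed grows \cite{AFS}.

The mechanism in \eqref{CSS} is different. The collision lasts for a time of order $1/v$, but the Lorentz force is of order $v$, so its effect stays of order one. The phases \eqref{Theta} are a nonlinear counterpart of the high velocity limit in linear magnetic scattering \cite{EW,Ni}.

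\subsection{Outline of the proof}
We never linearize around a soliton. The proof has three parts.

\emph{1. Construction.} As in \cite{Me}, we solve from times tending to $-\infty$ and pass to the limit. Self-duality implies that the charge is transported with a speed controlled by $D_+\phi$ alone (Lemma \ref{transport}). This is a form of Banica's inequality \cite{Ba}, which also drives the finite time argument of \cite{LL}. It replaces modulation theory. We combine it with a localized energy of the kind used in \cite{MM1}, built from a convex function of $x/t$ as in $N$-body scattering \cite{De}. We choose this function so that the Gronwall coefficient is close to the value $2/|t|$ dictated by pseudoconformal symmetry. The tails contribute only $t^{-4}$, so the estimate closes.

\emph{2. Collision.} The function $D_+\phi$ solves the same linear equation as $\phi$. This is a version, without symmetry, of the covariant conjugation identity of \cite{KKO1}. Two linear combinations of $\phi$ and $D_+\phi$ therefore split the solution exactly into two pieces, one for each soliton, even while the solitons overlap. A single second order quantity $\Psi$ controls both pieces in their own frames. It obeys a simple forced equation, from which we read off the phases.

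\emph{3. Inelasticity.} The conserved pseudoconformal energy limits how far the distribution of $x/t$ can move between a given time and $+\infty$. For two solitons to emerge, the variance of the charge around them could never exceed its incoming value. The collision law and a truncated virial identity show that it does exceed this value at a fixed time $t_1$.

Section \ref{sec2} collects the identities and estimates that we need. Sections \ref{sec3}, \ref{sec4} and \ref{sec5} carry out the three parts. Two elementary lemmas are proved in Appendix \ref{app}.

\section{Preliminaries}\label{sec2}

\subsection{Notations}
We write $\|\cdot\|_q$ for the norm of $L^q(\R^2)$ and $\|\cdot\|$ for $\|\cdot\|_2$. We identify $\R^2$ with $\C$, so that $a\cdot b=\re(\bar ab)$. Set
\[
\rho=|\phi|^2,\qquad p=(p_1,p_2)=-2iD,\qquad p_\pm=p_1\pm ip_2,\qquad J=\re(\bar\phi\,p\phi).
\]
Then $p$ is the velocity operator, $p_+^*=p_-$, and $8E=\|p_+\phi\|^2$. A vector field $u$ is read as a vector in $p-u$ and as the complex number $u_1+iu_2$ in $p_+-u$. We also put $s=v|t|$, where $v$ is the speed parameter. Implicit constants may depend on the solitons but never on $v$, unless $v$ is said to be fixed.

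We use the following Cauchy theory.

\begin{thm}[Lim \cite{Lim}]\label{lwp}
For $k\ge1$, \eqref{CSS} is locally well-posed in $H^k$ in the Coulomb gauge. The existence time is bounded below on bounded sets of data, and the solution depends continuously on the data. On bounded subsets of $H^1$ the local solution map is Lipschitz for the $L^2$ distance. An $H^k$ solution can be continued as long as its $H^1$ norm stays bounded.
\end{thm}

The identities below are computed for smooth solutions. In integrated form they extend by continuous dependence to $H^1$ solutions, or to $H^2$ solutions when they involve $p_+^2\phi$. Unbounded weights are handled by truncation. Since $\|A\phi\|\le\|A\|_4\|\phi\|_4\lesssim\|\phi\|^2\|\nabla|\phi|\|$, a bound on the charge and on $\|p\phi\|$ gives a bound in $H^1$.

\subsection{Bogomol'nyi operator}
For any function $w$,
\begin{equation}\label{current}
\bar w\,p_+w=\re(\bar w\,pw)-i\partial_+|w|^2,
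\end{equation}
and the last term is a divergence free vector field. If $u$ is a smooth gradient field, then $p-u$ is conjugate to $p$ by a phase. Since $F_{12}=-\rho/2$, the Bogomol'nyi identity takes the form
\begin{equation}\label{bog}
|(p-u)w|^2=|(p_+-u)w|^2+2\rho|w|^2+2\curl\re\big(\bar w(p-u)w\big).
\end{equation}

Given a solution $\phi$, let
\[
\cL:=iD_t+D_lD_l+\rho ,
\]
so that $\cL\phi=0$.

\begin{lem}\label{comm}
If $\cL w=0$, then $\cL(p_+w)=\bar\phi\,(\phi\,p_+w-w\,p_+\phi)$. In particular $\cL(p_+\phi)=0$.
\end{lem}

\begin{proof}
Let $D_-=D_1-iD_2$. Then $\cL=iD_t+D_-D_++\rho/2$ and $[D_-,D_+]=\rho$. The field equations give
\[
[iD_t,D_+]=-(F_{01}+iF_{02})=-\tfrac i2(J_1+iJ_2)=-\bar\phi D_+\phi+\tfrac12\partial_+\rho .
\]
Also $[D_-D_+,D_+]=\rho D_+$ and $[\rho/2,D_+]=-\frac12\partial_+\rho$. Adding the three commutators, we get $[\cL,D_+]=\rho D_+-\bar\phi D_+\phi$.
\end{proof}

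Suppose that $\cL w=0$ and $\cL w'=f$. Let $\theta$ be a real test function, evaluated at $x-at$ with $a\in\R^2$. Integration by parts gives
\begin{equation}\label{pair}
\frac d{dt}\int\theta\,\bar ww'=\int\Big(\nabla\theta\cdot\overline{(p-a)w}+i\Delta\theta\,\bar w\Big)w'-i\int\theta\,\bar wf ,
\end{equation}
where $\nabla\theta\cdot\overline{(p-a)w}=\sum_l\partial_l\theta\,\overline{(p_l-a_l)w}$.

\subsection{Transport of charge}
If $\cL w=0$, then \eqref{current} gives $\partial_t|w|^2+\dv(\bar w\,p_+w)=0$.

\begin{lem}\label{transport}
Let $w\in C_tH^1$ solve $\cL w=0$. Let $\theta(t,x)\ge0$ be locally Lipschitz with $|\nabla\theta|\le\lambda(t)$, and let $u$ be a vector field with $(\partial_t+u\cdot\nabla)\theta\le0$ almost everywhere. Then for $t'<t$,
\[
\|\theta w(t)\|-\|\theta w(t')\|\le\int_{t'}^t\lambda\,\big\|\one_{\{\nabla\theta\ne0\}}(p_+-u)w\big\|\,dt''.
\]
If $(\partial_t+u\cdot\nabla)\theta=0$, the same bound holds for the absolute value of the left side.
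\end{lem}

\begin{proof}
After truncating $\theta$ we have
\[
\frac12\frac d{dt}\|\theta w\|^2=\int\theta\,(\partial_t+u\cdot\nabla)\theta\,|w|^2+\int\theta\,\nabla\theta\cdot\big(\bar w(p_+-u)w\big).
\]
Apply the Cauchy-Schwarz inequality to the last integral.
\end{proof}

Taking $\theta=|x|$ shows that finite variance persists throughout the lifespan.

\subsection{Coercivity and compactness}
For a radius $r_0>0$ let $\mm(w):=\sup_{x_0}\|w\|_{L^2(B(x_0,r_0))}$.

\begin{lem}\label{coer}
There is an absolute constant $\epsilon_0>0$ such that the following holds for smooth gradient fields $u,u_1,u_2$.
\begin{enumerate}
\item If $\chi\ge0$ is bounded and Lipschitz, and $m:=\int_{\{\chi>0\}}\rho\le\epsilon_0^2$, then
\[
\|\chi(p-u)\phi\|^2\lesssim\|\chi(p_+-u)\phi\|^2+\|\phi\nabla\chi\|^2=:Y,\qquad\int\chi^2\rho^2\lesssim mY .
\]
\item If $\phi=w_1+w_2$ and $\mm(w_1),\mm(w_2)\le\epsilon_0$, then
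\[
\sum_j\|(p-u_j)w_j\|^2\lesssim\sum_j\Big(\|(p_+-u_j)w_j\|^2+r_0^{-2}\|w_j\|^2\Big).
\]
\end{enumerate}
\end{lem}

The case $w_2=0$ is allowed. By the diamagnetic inequality $2|\nabla|w||\le|(p-u)w|$, the left side in (2) controls $\|w_j\|_q$ for all $2\le q<\infty$. Once the solitons are given, we fix $r_0$ so that
\begin{equation}\label{r0}
\|Q_j\|_{L^2(B(x_0,2r_0))}\le\epsilon_0/4\qquad\text{for all }x_0\text{ and }j .
\end{equation}

\begin{lem}\label{ident}
Let $Q$ be a Jackiw-Pi soliton and let $\Theta$ be smooth and real. Let $\phi_k$ be bounded in $L^2\cap L^8$ with $|\phi_k|\to|Q|$ in $L^2_{\rm loc}$, and set $p^k=-2i\nabla+2A[\phi_k]$. Suppose that $\|w_k\|+\|p^kw_k\|$ is bounded and that
\[
|w_k|^2\to|Q|^2,\qquad \bar w_k\,p_+^kw_k\to2(\partial_+\Theta)|Q|^2
\]
as distributions. Then $A[\phi_k]$ is bounded and converges locally uniformly to $A[Q]$. Along a subsequence, $w_k\to e^{i\gamma}e^{i\Theta}Q$ in $L^2_{\rm loc}$ for some $\gamma\in\R$.
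\end{lem}

Both lemmas are proved in Appendix \ref{app}.

\subsection{Truncated virial identity}
Differentiating $J$ and commuting covariant derivatives, we find
\[
\partial_tJ_k+\partial_l\re(\overline{p_l\phi}\,p_k\phi)=\partial_k(\Delta\rho+\rho^2)+2(F_{0k}\rho-F_{kl}J_l).
\]
The last bracket vanishes by the field equations. For a symmetric matrix $H$ write $H(\Pi)=\sum H_{kl}\re(\bar\Pi_k\Pi_l)$. Together with $\partial_t\rho+\dv J=0$ we obtain
\begin{equation}\label{virial}
\frac{d^2}{dt^2}\int\beta\rho=\int\Big(\partial_t^2\beta\,\rho+2\nabla\partial_t\beta\cdot J+\nabla^2\beta(p\phi)-\Delta\beta\,\rho^2-\Delta^2\beta\,\rho\Big).
\end{equation}
We use three consequences, all for solutions of finite variance.

First, $\beta=|x|^2$ gives $\frac{d^2}{dt^2}\int|x|^2\rho=16E$. By \eqref{current}, it follows that
\begin{equation}\label{Lambda}
\Lambda:=\|(z-tp_+)\phi(t)\|
\end{equation}
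is conserved. Lemma \ref{transport} with $u=x/t$ then shows that, for every $1$-Lipschitz function $\vartheta\ge0$,
\begin{equation}\label{lip}
\Big|\,\|\vartheta(x/t)\phi(t)\|-\|\vartheta(x/t')\phi(t')\|\,\Big|\le\Lambda\Big(\frac1{t'}-\frac1t\Big),\qquad0<t'<t .
\end{equation}

Second, let $b(y)$ be smooth, with bounded derivatives of orders two to four. With $y=x/t$, set
\begin{equation}\label{Fdef}
u=\nabla b(y),\qquad U=y\cdot\nabla b-b-\tfrac12|\nabla b|^2,\qquad\cF=\|(p_+-u)\phi\|^2+2\int U\rho .
\end{equation}
By \eqref{current}, $\cF=8E-2\frac d{dt}\int t\,b(x/t)\rho$. Hence \eqref{virial} gives
\begin{equation}\label{Fdot}
\frac{d\cF}{dt}=-\frac2t\int\Big(\nabla^2b\big((p-y)\phi\big)-\Delta b\,\rho^2-t^{-2}\Delta^2b\,\rho\Big).
\end{equation}

Third, for a bounded smooth weight $\omega$, evaluated at $x-at$,
\begin{equation}\label{vir3}
\frac{d^2}{dt^2}\int\omega\rho=\int\Big(\nabla^2\omega\big((p-a)\phi\big)-\Delta\omega\,\rho^2-\Delta^2\omega\,\rho\Big).
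\end{equation}

Our truncation of $|x|^2$ varies slowly in $\log|x|$. Fix a smooth function $\eta_0$ with $0\le\eta_0'\le1$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[2,\infty)$. For $R>0$ and $0<\sigma\le1$ put
\begin{equation}\label{omega}
\eta(r)=\eta_0\big(\sigma\log(r/R)\big),\qquad\omega(r)=2\int_0^r(1-\eta(r'))\,r'dr',\qquad R'=Re^{2/\sigma}.
\end{equation}
Then $\omega=r^2$ for $r\le R$, and $\omega$ is constant for $r\ge R'$. Viewing $\omega$ as a radial function of $x$, we have
\begin{equation}\label{omega2}
\begin{gathered}
(1-\eta)r^2\le\omega\le\min(r,R')^2,\qquad\nabla\omega=2(1-\eta)x,\qquad0\le r\eta'\le\sigma,\\
\nabla^2\omega=2(1-\eta)I-2r\eta'\,\frac{x\otimes x}{r^2},\qquad R|\nabla^3\omega|+R^2|\nabla^4\omega|\lesssim1 .
\end{gathered}
\end{equation}

\section{Construction of multi-solitons}\label{sec3}

The case $n=1$ is trivial, so let $n\ge2$. For later use we take $v_j=v\nu_j$, where $\nu_1,\dots,\nu_n$ are fixed and distinct and $v\ge1$. Theorem \ref{thmA} is the case $v=1$. Let
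\[
\dd(t,x)=\min_j|x-v_jt|,
\]
and let $\Omega_j(t)$ be the set where the minimum is attained at $j$.

\subsection{Uniform estimates}
Let $\sigma=1/100$ and $\delta=\frac13e^{-200}\min_{i\ne j}|\nu_i-\nu_j|$. Use \eqref{omega} with $R=\delta v$, so that $R'=\frac13\min_{i\neq j}|v_i-v_j|$. The function
\[
b(y)=\tfrac12|y|^2-\tfrac12\omega\big(\min_j|y-v_j|\big)
\]
is smooth, and we define $u$, $U$, $\cF$ by \eqref{Fdef}. On $\Omega_j$ write $y'=y-v_j$ and $r=|y'|=\dd/|t|$. By \eqref{omega2},
\begin{equation}\label{bprop}
u=v_j+\eta y',\qquad0\le\nabla^2b\le hI\ \text{ with }h:=\eta+r\eta',\qquad2U=\omega-(1-\eta)^2r^2\ge\eta(1-\eta)r^2 .
\end{equation}
Where $\dd\le\delta s$ we have $u=v_j$ and $h=U=0$. Moreover $|\nabla_xh|\lesssim s^{-1}$ and $t^{-2}|\Delta^2b|\lesssim s^{-2}$.

Let $T_k=-k$ and $s_k=vk$. Let $\chi_k$ be a standard cutoff, equal to $1$ for $|x|\le\delta s_k/2$ and supported in $|x|<\delta s_k$. Let $\phi_k$ be the smooth solution with data
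\[
\phi_k(T_k)=\sum_je^{i\vartheta_j}(\chi_kQ_j)^{[v_j]}(T_k).
\]
The phases $\vartheta_j$ are chosen as follows. On the disc $B(v_jT_k,2\delta s_k)$, the potential generated by the other pieces is smooth and curl free, and we write it as $-\nabla\vartheta_j$. Since $Q_j$ solves the Bogomol'nyi equation, on this disc $(p_+-v_j)\phi_k(T_k)$ equals a phase factor times a translate of
\[
-2i\,Q_j\partial_+\chi_k+2\big(A[\chi_kQ_j]-A[Q_j]\big)\chi_kQ_j .
\]
The difference of the potentials is $O(s_k^{-5})$ in $C^1$. Therefore
\begin{equation}\label{init}
\cF(T_k)\lesssim s_k^{-6},\qquad\|(p_+-v_j)^2\phi_k(T_k)\|_{L^2(\Omega_j)}\lesssim s_k^{-3}.
\end{equation}
The decay of the solitons also gives a constant $C_0$ with $\|(\dd-K)_+\phi_k(T_k)\|\le C_0/K$ for all $K>0$.

\begin{prop}\label{unif}
There are $B,L\ge1$, independent of $v$, such that for large $k$ the solution $\phi=\phi_k$ exists on $[T_k,-L/v]$ and satisfies there
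\begin{gather}
\|(p_+-u)\phi\|\le Bvs^{-2},\label{ua}\\
\|(\dd-K)_+\phi\|\le C_0K^{-1}+Bs^{-1}\qquad\text{for all }K>0,\label{ub}\\
\big|\,\|\theta(x-v_jt)\phi\|-\|\theta Q_j\|\,\big|\le Bs^{-1},\label{uc}\\
\mm(\phi)\le\epsilon_0/2,\qquad\|(p-u)\phi\|\lesssim1+vs^{-2}.\label{ud}
\end{gather}
In \eqref{uc}, $\theta\ge0$ is any $1$-Lipschitz function supported in $|x|\le\delta s/2$.
\end{prop}

\begin{proof}
Take $B=\max(1,8C_0/\delta)$. We assume on an initial interval that
\begin{equation}\label{boot}
\cF(t)\le B^2v^2s^{-4},
\end{equation}
and we improve this bound for $s\ge L$, with $L$ large. Let $W=(p_+-u)\phi$.

\textbf{Step 1. Location of the charge.}
Since $U\ge0$, \eqref{boot} gives \eqref{ua} and $\int_{T_k}^t\|W\|\le B/s$. On $\Omega_j$ we have $(\partial_t+u\cdot\nabla)\dd=\eta\,\dd/t$, which is nonpositive because $t<0$. So Lemma \ref{transport} gives \eqref{ub}. It also gives \eqref{uc}, because $u=v_j$ on the support of $\theta(x-v_jt')$ for all $t'\le t$.

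Taking $K=\delta s/4$ in \eqref{ub}, we get
\begin{equation}\label{Z}
Z:=\|\dd\,\phi\|_{L^2(\dd\ge\delta s/2)}\le3B/s,\qquad m:=\int_{\{\dd\ge\delta s/2\}}\rho\lesssim s^{-4}.
\end{equation}

Consider a disc $B(x_0+v_jt,r_0)$. If $|x_0|+2r_0\le\delta s/2$, apply \eqref{uc} to $\theta=\min(r_0,(2r_0-|x-x_0|)_+)$ and use \eqref{r0}. Every other disc of radius $r_0$ lies in $\{\dd\ge\delta s/4\}$, where \eqref{ub} applies. This proves $\mm(\phi)\le\epsilon_0/2$ for $L$ large. Lemma \ref{coer}(2) gives the second bound in \eqref{ud}. Since $|u|\lesssim v+\dd/|t|$, the $H^1$ norm is bounded by a constant that depends only on $v$. So the solution continues as long as \eqref{boot} holds.

\textbf{Step 2. Lower order terms.}
Let $\Pi=(p-y)\phi$ and $\Pi_+=(p_+-y)\phi$. Choose $\chi$ equal to $1$ on $\{\dd\ge\delta s\}$ and to $0$ on $\{\dd\le\delta s/2\}$, with $|\nabla\chi|\lesssim s^{-1}$. Lemma \ref{coer}(1), the bound $|u-y|\le\dd/|t|$ and \eqref{Z} give
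\[
\|\chi\Pi\|\le\|\chi(p-u)\phi\|+Z/|t|\lesssim vs^{-2},\qquad\int\chi^2\rho^2\lesssim v^2s^{-8}.
\]
We multiply \eqref{bog}, for the gradient field $y$, by $h$ and integrate:
\[
\int h|\Pi|^2\le\int h|\Pi_+|^2+2\int h\rho^2+2\int|\nabla h||\phi||\Pi|\le\int h|\Pi_+|^2+Cv^2s^{-5}.
\]
In \eqref{Fdot} we have $t<0$ and $\Delta b\ge0$, and the term with $\Delta^2b$ is $O(s^{-2}m)$. Hence
\begin{equation}\label{step2}
\frac{d\cF}{dt}\le\frac2{|t|}\Big(\int h|\Pi_+|^2+Cv^2s^{-5}\Big).
\end{equation}

\textbf{Step 3. The main term.}
We have $\Pi_+=W-(1-\eta)y'\phi$. By convexity and \eqref{bprop},
\[
\eta|\Pi_+|^2\le|W|^2+\eta(1-\eta)r^2\rho\le|W|^2+2U\rho .
\]
Also $r\eta'|\Pi_+|^2\le2\sigma\big(|W|^2+t^{-2}\dd^2\rho\,\one_{\{\dd\ge\delta s\}}\big)$. Therefore
\[
\int h|\Pi_+|^2\le(1+2\sigma)\cF+2\sigma t^{-2}Z^2\le(1+20\sigma)B^2v^2s^{-4}=\tfrac65B^2v^2s^{-4}.
\]
For $L$ large, \eqref{step2} becomes $d\cF/dt\le3|t|^{-1}B^2v^2s^{-4}$. Integrating and using \eqref{init}, we get
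\[
\cF(t)\le\cF(T_k)+\tfrac34B^2v^2s^{-4}\le\tfrac78B^2v^2s^{-4}
\]
for large $k$. This closes the bootstrap.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
Fix $v$ and let $T=-L/v$. The sequence $\phi_k(T)$ is bounded in $H^1$ and has bounded variance, so a subsequence converges in $L^2$. Let $\phi$ be the solution with the limit as data at time $T$.

The $H^1$ bound on $\phi_k$ is uniform in $t$ and $k$. Applying Theorem \ref{lwp} on successive intervals of fixed length, we see that $\phi$ exists on $(-\infty,T]$. Moreover $\phi_k(t)\to\phi(t)$ in $L^2$ and weakly in $H^1$ for every $t\le T$. Hence $\phi$ satisfies \eqref{ua}--\eqref{ud}, and $\|\phi\|^2=\sum_j\|Q_j\|^2$.

We also record a bound for \eqref{Lambda}. On $\Omega_j$ at time $T_k$ we have
\[
(z-T_kp_+)\phi_k=(z-v_jT_k)\phi_k-T_k(p_+-v_j)\phi_k .
\]
The last term tends to $0$ in $L^2$ by \eqref{init}. Conservation and weak lower semicontinuity then give, for the limit $\phi$,
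\begin{equation}\label{LV}
\Lambda^2\le V:=\sum_j\int|x|^2|Q_j|^2dx .
\end{equation}

Now let $t\to-\infty$ along any sequence. The functions $e^{-iv_j\cdot x/2}\phi(t,x+v_jt)$ are bounded in $H^1$. By \eqref{uc} and Rellich's theorem their moduli converge to $|Q_j|$ in $L^2_{\rm loc}$. By \eqref{ua}, Lemma \ref{ident} applies with $\Theta=0$. Since the charges add up, along a subsequence there are phases $\gamma_j(t)$ such that
\[
\varepsilon(t):=\phi(t)-\sum_je^{i\gamma_j(t)}Q_j^{[v_j]}(t)\to0\qquad\text{in }L^2 .
\]
As $\varepsilon$ is bounded in $H^1$, it also tends to $0$ in $L^4$.

It remains to estimate the gradient. We have
\[
\big|(p_+-u)Q_j^{[v_j]}\big|\le\Big(|u-v_j|+2\big|A[\phi]-A[Q_j](x-v_jt)\big|\Big)|Q_j(x-v_jt)| .
\]
This tends to $0$ in $L^2$, by Lemma \ref{ident} and the bound $|u-v_j|\le3|x-v_jt|/|t|$. So $(p_+-u)\varepsilon\to0$ in $L^2$, and \eqref{bog} gives $(p-u)\varepsilon\to0$. Finally $A$ is bounded, $|u|\lesssim v+\dd/|t|$, and $\|\dd\,\varepsilon\|$ is bounded. Hence $\nabla\varepsilon\to0$ in $L^2$. The sequence of times was arbitrary, so the theorem follows. \qed

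\begin{proof}[Proof of Corollary \ref{corA}]
Apply Theorem \ref{thmA} with $Q_j=Q^{(N_j-1)}$ and $v_j=-x^j$. By pseudoconformal invariance \cite{BBS,Huh1},
\[
\psi(t,x)=t^{-1}e^{i|x|^2/4t}\phi(-1/t,x/t)
\]
is a solution for small $t>0$. It lies in $H^1$ because $\phi$ has finite variance. The limit of $|\psi|^2$ follows from Theorem \ref{thmA}. Since $\|\psi(t)\|_4^4\sim t^{-2}$, conservation of energy gives $\|\nabla\psi(t)\|\sim t^{-1}$.
\end{proof}

\section{The collision}\label{sec4}

From now on $n=2$, $v_1=v$ and $v_2=-v$. We write $\phi=\phi_v$, and $o(1)$ refers to the limit $v\to\infty$.

\subsection{Splitting of the solution}
Define
\[
\phi^{(1)}=\frac{(v+p_+)\phi}{2v},\qquad\phi^{(2)}=\frac{(v-p_+)\phi}{2v},\qquad\Psi=\frac{(p_+^2-v^2)\phi}{2v}.
\]
Then $\phi=\phi^{(1)}+\phi^{(2)}$, and
\begin{equation}\label{alg}
(p_+-v_1)\phi=-2v\phi^{(2)},\qquad(p_+-v_2)\phi=2v\phi^{(1)},\qquad(p_+-v_1)\phi^{(1)}=\Psi=-(p_+-v_2)\phi^{(2)} .
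\end{equation}
By Lemma \ref{comm}, $\cL\phi^{(j)}=0$. We apply that lemma again with $w=\phi^{(1)}$. Since $p_+\phi=v(\phi^{(1)}-\phi^{(2)})$, the result is
\begin{equation}\label{Psi}
\cL\Psi=\rho\Psi+2v\,\bar\phi\,\phi^{(1)}\phi^{(2)} .
\end{equation}
The potential $\rho$ is real. In the fast time $\tau=vt$ we therefore have
\begin{equation}\label{Psidot}
\Big|\frac d{d\tau}\|\Psi\|\Big|\le2\|\phi\,\phi^{(1)}\phi^{(2)}\| .
\end{equation}

The right side measures the overlap of the two pieces. Let $\mu(t)=\max_j\|\phi^{(j)}\|_{L^2(\R^2\setminus\Omega_j)}$. H\"older's inequality on each $\Omega_j$ gives, for $w\in\{\phi,\phi^{(1)},\phi^{(2)}\}$,
\begin{equation}\label{overlap}
\|w\,\phi^{(1)}\phi^{(2)}\|\lesssim\mu^{9/10}\max_j\|\phi^{(j)}\|_{42}^{21/10}.
\end{equation}

\begin{lem}\label{pre}
There is $L'$, independent of $v$, such that for $t<0$ and $s\ge L'$ we have $\phi(t)\in H^2$ and
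\begin{equation}\label{pre1}
\|\phi^{(j)}-\one_{\Omega_j}\phi\|\lesssim s^{-2},\qquad\|\Psi\|\lesssim s^{-4/5}.
\end{equation}
\end{lem}

\begin{proof}
We argue with the smooth solutions $\phi_k$. On $\Omega_j$ we have $|u-v_j|=\eta\,\dd/|t|$. So \eqref{ua} and \eqref{Z} give
\[
\|(p_+-v_j)\phi\|_{L^2(\Omega_j)}\lesssim vs^{-2}.
\]
By \eqref{alg} this is the first bound in \eqref{pre1}. It implies $\mu\lesssim s^{-2}$, and by \eqref{ud} also $\mm(\phi^{(j)})\le\epsilon_0$ for $s\ge L'$.

By \eqref{init}, $\|\Psi(T_k)\|\to0$. As long as $\|\Psi\|\le1$, Lemma \ref{coer}(2) with $w_j=\phi^{(j)}$ and $u_j=v_j$ bounds $\|\phi^{(j)}\|_{42}$. Then \eqref{Psidot} and \eqref{overlap} give
\[
\|\Psi(t)\|\le\|\Psi(T_k)\|+Cs^{-4/5}.
\]
This closes the argument if $L'$ is large.

For fixed $v$, the bounds on $\Psi$ and on the $H^1$ norm give a bound in $H^2$, by ellipticity of $\partial_+$. We can therefore pass to the limit in $k$.
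\end{proof}

\subsection{Estimates through the collision}
Recall that $t_*=v^{-1/4}$, and let $s_*=vt_*=v^{3/4}$.

\begin{prop}\label{through}
For large $v$, the solution exists on $[-t_*,t_*]$ and satisfies there
\begin{gather}
\|\Psi\|+\sum_j\|(p-v_j)\phi^{(j)}\|\lesssim1,\label{ta}\\
\|\phi^{(j)}\|_{L^2(|x-v_jt|\ge2K)}\lesssim K^{-2}+t_*K^{-1}\qquad\text{for }1\le K\le s_* .\label{tb}
\end{gather}
For every $2\le q<\infty$, uniformly for $|t|\le t_*$,
\begin{equation}\label{tc}
|\phi^{(j)}(t,\cdot+v_jt)|\to|Q_j|\quad\text{in }L^q\qquad\text{as }v\to\infty .
\end{equation}
Finally, for $\ell\ge2$ and $w\in\{\phi,\phi^{(1)},\phi^{(2)}\}$,
\begin{equation}\label{td}
\int_{\ell\le|\tau|\le s_*}\|w\,\phi^{(1)}\phi^{(2)}\|\,d\tau\lesssim\ell^{-4/5}+o(1).
\end{equation}
\end{prop}

\begin{proof}
Let $q_1=|Q_1(x_1-\tau,x_2)|$ and $q_2=|Q_2(x_1+\tau,x_2)|$, and set
\[
C_*=2+2\int_\R\|(q_1+q_2)q_1q_2\|\,d\tau .
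\]
This is finite by the decay of the solitons. We assume that $\|\Psi\|\le C_*$ on an interval $[-t_*,t']$ with $t'\le t_*$. On this interval we derive the other statements and improve the assumption.

\textbf{Step 1. The two densities are frozen.}
By Lemma \ref{transport} and \eqref{alg}, every $1$-Lipschitz $\theta\ge0$ satisfies
\begin{equation}\label{frozen}
\Big|\,\|\theta(x-v_jt)\phi^{(j)}(t)\|-\|\theta(x+v_jt_*)\phi^{(j)}(-t_*)\|\,\Big|\le2C_*t_* .
\end{equation}
Take $\theta=\min(K,(|x|-K)_+)$ with $1\le K\le s_*$. By \eqref{ub} and \eqref{pre1}, the norm at time $-t_*$ is $O(K^{-1})$. This proves \eqref{tb}.

For compactly supported $\theta$, \eqref{uc} and \eqref{pre1} show that the norm at time $-t_*$ is $\|\theta Q_j\|+o(1)$. Hence the measures $|\phi^{(j)}(t,\cdot+v_jt)|^2dx$ converge weakly to $|Q_j|^2dx$, uniformly in $t$, and they are tight by \eqref{tb}. By \eqref{r0} it follows that $\mm(\phi^{(j)})\le\epsilon_0$ for large $v$.

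Lemma \ref{coer}(2) now gives \eqref{ta}. In particular the solution continues as long as our assumption holds. Also $|\phi^{(j)}|$ is bounded in $H^1$, so Rellich's theorem and \eqref{tb} give \eqref{tc}.

\textbf{Step 2. The overlap.}
Outside $\Omega_j$ we have $|x-v_jt|\ge s$. So \eqref{tb} gives $\mu\lesssim s^{-2}+t_*s^{-1}$ for $2\le s\le s_*$. By \eqref{overlap}, the integral in \eqref{td} is at most a constant times
\[
\ell^{-4/5}+t_*^{9/10}s_*^{1/10}=\ell^{-4/5}+v^{-3/20}.
\]
This proves \eqref{td}, with a constant depending on $C_*$.

For $|\tau|\le\ell$, \eqref{tc} with $q=6$ gives
\[
\|\phi\,\phi^{(1)}\phi^{(2)}\|\le\|(q_1+q_2)q_1q_2\|+o(1).
\]
We integrate \eqref{Psidot} from $-t_*$, where $\|\Psi\|=o(1)$ by Lemma \ref{pre}, and obtain
\[
\|\Psi(t)\|\le C_*-2+C\ell^{-4/5}+o(1).
\]
Choosing first $\ell$ and then $v$ large, we get $\|\Psi\|\le C_*-1$. This closes the bootstrap.
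\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
Let $\theta\in C_c^\infty$ be real, evaluated at $x-v_1t$. We apply \eqref{pair} with $w=\phi^{(1)}$, $w'=\Psi$ and $a=v_1$. By \eqref{Psi} and \eqref{ta}, for $|t|\le t_*$,
\begin{equation}\label{kick}
\frac d{dt}\int\theta\,\overline{\phi^{(1)}}\,\Psi=O_\theta(1)-2iv\int\theta\,|\phi^{(1)}|^2|\phi^{(2)}|^2-2iv\int\theta\,|\phi^{(1)}|^2\,\overline{\phi^{(1)}}\,\phi^{(2)} .
\end{equation}

The last term is oscillatory. By \eqref{alg}, $2v\phi^{(2)}=-\Psi-(p_+-v_1)\phi^{(2)}$. With $g=\theta|\phi^{(1)}|^2\phi^{(1)}$ we get
\[
2v\int\bar g\,\phi^{(2)}=-\int\bar g\,\Psi-\int\overline{(p_--v_1)g}\;\phi^{(2)} .
\]
Moreover
\[
|(p_--v_1)g|\lesssim_\theta|\phi^{(1)}|^2\big(|(p-v_1)\phi^{(1)}|+|\phi^{(1)}|\big).
\]
So by \eqref{ta} and the $L^6$ bounds, the last term in \eqref{kick} is also $O_\theta(1)$.

We integrate \eqref{kick} over $[-t_*,t_*]$. The bounded terms contribute $o(1)$, and so does the boundary term at $-t_*$. For the remaining term we use \eqref{tc} on $|\tau|\le\ell$ and \eqref{td} on $|\tau|\ge\ell$, and then let $\ell\to\infty$. The result is
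\begin{align*}
\int\theta\,\overline{\phi^{(1)}}\,\Psi\,dx\,\Big|_{t=t_*}&\to-2i\int\theta(x)|Q_1(x)|^2\int_\R|Q_2(x_1+2\tau,x_2)|^2d\tau\,dx\\
&=-i\int\theta\,\varrho_2|Q_1|^2=2\int\theta\,(\partial_+\Theta_1)|Q_1|^2 .
\end{align*}

Recall that $\Psi=(p_+-v_1)\phi^{(1)}$. By this limit and Proposition \ref{through}, Lemma \ref{ident} applies along any sequence $v\to\infty$ to the functions
\[
e^{-iv_1\cdot x/2}\phi^{(1)}(t_*,x+v_1t_*),
\]
with $\Theta=\Theta_1$ and with the connection generated by $\phi(t_*,\cdot+v_1t_*)$. A subsequence converges to $e^{i\gamma}e^{i\Theta_1}Q_1$ in $L^2_{\rm loc}$, and hence in $L^2$ by \eqref{tb}.

For $\phi^{(2)}$ the computation is the same with $-\Psi$ in place of $\Psi$. This reverses the sign of the source in \eqref{Psi} and produces $i\varrho_1=2\partial_+\Theta_2$. Adding the two pieces gives \eqref{after}. At time $-t_*$ we have $\|\Psi\|=o(1)$, so Lemma \ref{ident} with $\Theta=0$ gives \eqref{before}. \qed

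\section{Inelasticity}\label{sec5}

\subsection{Estimates after the collision}
We now follow the solution for a time that does not depend on $v$.

\begin{prop}\label{post}
There are $t_1,c_0,R_0>0$ such that, for large $v$, the solution exists on $(-\infty,t_1]$. For $t\in[t_*,t_1]$ and $j=1,2$ it satisfies
\begin{gather}
\|(p-v_j)\phi\|_{L^2(|x-v_jt|\le s/2)}\lesssim1,\qquad\|\phi\|_{L^2(|x-v_jt|\le R_0)}\ge1,\label{pa}\\
\inf_{a\in\C}\|(p_+-a)\phi\|_{L^2(|x-v_1t|\le R_0)}\ge c_0 .\label{pb}
\end{gather}
Moreover, for every $\theta\in C_c^\infty$,
\begin{equation}\label{pc}
\int\theta(x-v_jt_*)\,\bar\phi\,(p_+-v_j)\phi\,dx\,\Big|_{t=t_*}\to2\int\theta\,(\partial_+\Theta_j)|Q_j|^2 .
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1. Upper bound for the energy.}
Let $b_1$ be a smooth even convex function on $\R$, equal to $|r|-\frac12$ for $|r|\ge\frac12$, with $b_1'$ concave on $[0,\infty)$. In this proof $u$, $U$, $\cF$ are defined by \eqref{Fdef} with $b(y)=v^2b_1(y_1/v)$.

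For $|x_1|\ge s/2$ we have $u=v\sgn x_1$ and $U=0$. On $[0,\frac12]$ concavity gives $b_1'(r)\ge2r$, and so
\[
\big(rb_1'-b_1-\tfrac12(b_1')^2\big)'=(r-b_1')b_1''\le-\tfrac12b_1'b_1''.
\]
Integrating from $r$ to $\frac12$, we get $U\ge\frac14(v^2-|u|^2)\ge\frac14(v-|u|)^2$. Writing $\cF_0=\|(p_+-v\sgn x_1)\phi\|^2$, we deduce that
\[
\cF_0\lesssim\cF\lesssim\cF_0+v^2\int_{\{|x_1|\le s/2\}}\rho .
\]
By \eqref{alg} and \eqref{tb}, this gives $\cF(t_*)\lesssim v^2(s_*^{-2}+t_*s_*^{-1})^2\lesssim1$.

Assume that $\cF\le\cF(t_*)+1$ on an interval $[t_*,t']$ with $t'\le1$. On $\Omega_j$ we have $(z-v_jt)\phi=(z-tp_+)\phi+t(p_+-v_j)\phi$. So \eqref{LV} gives
\begin{equation}\label{dphi}
\|\dd\,\phi\|\le\Lambda+t\,\cF_0^{1/2}\lesssim1 .
\end{equation}
The charge in $\{|x_1|\le3s/4\}$ is therefore $O(s^{-2})$.

Now $t>0$ and $b$ is convex, so the first term in \eqref{Fdot} has a favorable sign. We apply Lemma \ref{coer}(1) with a cutoff equal to $1$ on $\{|x_1|\le s/2\}$ and supported in $\{|x_1|\le3s/4\}$. This gives $d\cF/dt\lesssim t^{-1}s^{-2}$. Hence $\cF\le\cF(t_*)+O(s_*^{-2})$, which improves the assumption.

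\textbf{Step 2. No concentration.}
Let $\theta\ge0$ be $1$-Lipschitz and supported in $|x|\le s_*/2$. By Lemma \ref{transport}, the norm $\|\theta(x-v_jt)\phi(t)\|$ changes by $O(t)$ between $t_*$ and $t$. We combine this with \eqref{after}, \eqref{r0} and \eqref{dphi}, as in Step 1 of the proof of Proposition \ref{unif}. If $t_1$ is small and $v$ is large, we obtain $\mm(\phi)\le\epsilon_0$ for $t\le t_1$. We also obtain the second bound in \eqref{pa}, for a suitable $R_0$.

Lemma \ref{coer}(2) now gives $\|(p-u)\phi\|\lesssim1$. So the solution exists up to time $t_1$, and \eqref{pa} holds.

By \eqref{pa}, the functions $e^{-iv_j\cdot x/2}\phi(t_*,x+v_jt_*)$ are bounded in $H^1_{\rm loc}$. By \eqref{after} they converge, up to constant phases, to $e^{i\Theta_j}Q_j$, strongly in $L^2_{\rm loc}$ and weakly in $H^1_{\rm loc}$. Their connections converge locally uniformly to $A[Q_j]$, by Lemma \ref{ident}. This proves \eqref{pc}.

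\textbf{Step 3. Lower bound for the energy.}
The function $\varrho_2$ is not constant, and $Q_1\ne0$ almost everywhere. So there are real test functions $\theta_0,\theta_1$ with
\[
\int\theta_0|Q_1|^2=1,\qquad\int\theta_1|Q_1|^2=0,\qquad\int\theta_1\varrho_2|Q_1|^2=1 .
\]
Enlarging $R_0$, we may assume that they are supported in $B(0,R_0)$. Set
\[
\mathcal N_l(t)=\int\theta_l(x-v_1t)\rho,\qquad\mathcal J_l(t)=\int\theta_l(x-v_1t)\,\bar\phi\,(p_+-v_1)\phi,\qquad l=0,1 .
\]
Both $\phi$ and $(p_+-v_1)\phi$ are annihilated by $\cL$. So \eqref{pair} and \eqref{pa} show that $\mathcal N_l$ and $\mathcal J_l$ have bounded derivatives. By \eqref{after} and \eqref{pc}, up to errors $O(t_1)+o(1)$ we have
\[
\mathcal N_0=1,\qquad\mathcal N_1=0,\qquad\mathcal J_1=-i,
\]
and $\mathcal J_0$ is bounded.

At a given time let $\theta=\theta_1-(\mathcal N_1/\mathcal N_0)\theta_0$, so that $\int\theta(x-v_1t)\rho=0$. After decreasing $t_1$, we get for every $a\in\C$
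\[
\Big|\int\theta(x-v_1t)\,\bar\phi\,(p_+-a)\phi\Big|=\Big|\mathcal J_1-\frac{\mathcal N_1}{\mathcal N_0}\mathcal J_0\Big|\ge\frac12 .
\]
The Cauchy-Schwarz inequality gives \eqref{pb}.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
For $a=(a_1,a_2)\in\C^2$ let $\dd_a(t,x)=\min_j|x-a_jt|$. Recall the incoming variance $V$ from \eqref{LV}.

\textbf{Step 1. The variance exceeds $V$ at time $t_1$.}
We claim that there are $R',c_1>0$ such that, for large $v$ and every $a$,
\begin{equation}\label{claim}
\int\min(\dd_a,R')^2\rho\,dx\,\Big|_{t=t_1}\ge V+c_1 .
\end{equation}

Let $K=(R_0+\sqrt{V+1})/t_1$. Suppose first that some $v_j$ is at distance more than $K$ from both $a_1$ and $a_2$. Then $\dd_a\ge\sqrt{V+1}$ on $B(v_jt_1,R_0)$. By \eqref{pa}, \eqref{claim} holds whenever $R'\ge\sqrt{V+1}$ and $c_1\le1$.

Otherwise, for $v>K$, we may label the points so that $a_j=v_j+\alpha_j$ with $|\alpha_j|\le K$. Let $\omega$ and $R'$ be as in \eqref{omega}, with $R\ge R_0+Kt_1$ and $\sigma$ to be chosen. Set
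\[
I(t)=\int\omega(\dd_a)\rho\,dx .
\]
For large $v$ and $t\in[t_*,t_1]$, the discs $B(a_jt,R')$ are disjoint, and each lies in $\{|x-v_jt|\le s/2\}$. Hence $\omega(\dd_a)=\sum_j\omega(|x-a_jt|)-\omega(R')$. By \eqref{pa}, the norm of $(p-a_j)\phi$ on $B(a_jt,R')$ is at most a constant $C_K$.

By \eqref{vir3} and \eqref{omega2}, with $\eta$ evaluated at $|x-a_jt|$,
\[
I''\ge2\sum_j\int(1-\eta)\big(|(p-a_j)\phi|^2-2\rho^2\big)-C_K(\sigma+R^{-2}).
\]
We insert \eqref{bog}. The curl term costs $C_K/R$. Since $\eta=0$ on $B(a_1t,R)\supset B(v_1t,R_0)$, \eqref{pb} gives
\[
I''\ge2\sum_j\int(1-\eta)|(p_+-a_j)\phi|^2-C_K(\sigma+R^{-1})\ge2c_0^2-C_K(\sigma+R^{-1}).
\]
We fix $\sigma$ small. For all large $R$ we then have $I''\ge c_0^2$ on $[t_*,t_1]$.

Next we compute the initial values. By \eqref{after} and \eqref{pc}, uniformly for $|\alpha_j|\le K$,
\[
I(t_*)=\sum_j\int\omega|Q_j|^2+o(1),\qquad I'(t_*)=\sum_j\int\nabla\omega\cdot(2\nabla\Theta_j-\alpha_j)|Q_j|^2+o(1).
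\]
As $R\to\infty$, the first sum tends to $V$. The second tends, uniformly in $\alpha$, to
\[
2\sum_j\int x\cdot(2\nabla\Theta_j-\alpha_j)|Q_j|^2=-2\int x_2\varrho_2\varrho_1\,dx_2+2\int x_2\varrho_1\varrho_2\,dx_2-2\sum_j\alpha_j\cdot\int x|Q_j|^2 .
\]
The first two terms cancel. The third vanishes because the collision is head-on.

Choosing $R$ large and then $v$ large, we obtain $I(t_1)\ge V+\frac14c_0^2t_1^2$ from Taylor's formula. Since $\omega(\dd_a)\le\min(\dd_a,R')^2$, this proves \eqref{claim}.

\textbf{Step 2. The excess persists.}
Let $t\in[t_1,T_+)$ and $x',x''\in\R^2$. Take $a=(x'/t,x''/t)$ and
\[
\vartheta(y)=\min\big(|y-a_1|,\,|y-a_2|,\,R'/t_1\big).
\]
By \eqref{lip}, \eqref{claim} and \eqref{LV},
\[
\|\vartheta(x/t)\phi(t)\|\ge\|\vartheta(x/t_1)\phi(t_1)\|-\frac\Lambda{t_1}\ge\frac{\sqrt{V+c_1}-\sqrt V}{t_1}=:c_2>0 .
\]
For any $c>0$ it follows that
\[
c_2^2\le c^2\|\phi\|^2+\Big(\frac{R'}{t_1}\Big)^2\int_{\{|x-x'|\ge ct,\ |x-x''|\ge ct\}}\rho(t,x)\,dx .
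\]
Taking $c$ small gives \eqref{inel}. \qed

\begin{proof}[Proof of Corollary \ref{corC}]
Suppose that such a family exists, and let $\vartheta(y)=\min(\min_j|y-a_j|,R)$. Then $\|\vartheta(x/t)\phi(t)\|\to0$ as $t\to\infty$. By \eqref{lip}, $\|\vartheta(x/t)\phi(t)\|\le\Lambda/t$ for all $t>0$. Letting $R\to\infty$, we get
\[
\big\|\min_j|x-a_jt|\,\phi(t)\big\|\le\Lambda .
\]
By Fatou's lemma every $\tilde Q_j$ is localized, and so has degree at least $2$. By conservation of charge the degrees add up to $N_1+N_2\le5$. There are thus at most two solitons, which contradicts \eqref{inel}.
\end{proof}

\appendix

\section{Coercivity and compactness}\label{app}

\begin{proof}[Proof of Lemma \ref{coer}]
Apply the Sobolev inequality $\|g\|_2\lesssim\|\nabla g\|_1$ to $g=\chi|w|^2$. With the diamagnetic inequality this gives
\begin{equation}\label{GN}
\int\chi^2|w|^4\lesssim\|w\|_{L^2(\chi>0)}^2\Big(\|\chi(p-u)w\|^2+\|w\nabla\chi\|^2\Big).
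\end{equation}
Multiplying \eqref{bog} by $\chi^2$ and integrating, we get
\[
\|\chi(p-u)\phi\|^2\le\|\chi(p_+-u)\phi\|^2+2\int\chi^2\rho^2+4\|\phi\nabla\chi\|\,\|\chi(p-u)\phi\| .
\]
For small $\epsilon_0$, the quartic term is absorbed by means of \eqref{GN}. This proves (1).

For (2), we sum \eqref{GN} over a partition of unity $\sum_i\chi_i^2=1$ subordinate to discs of radius $r_0$ with bounded overlap. This yields
\[
\|w_j\|_4^4\lesssim\mm(w_j)^2\big(\|(p-u_j)w_j\|^2+r_0^{-2}\|w_j\|^2\big).
\]
On the other hand, \eqref{bog} and $\rho\le2|w_1|^2+2|w_2|^2$ give
\[
\sum_j\|(p-u_j)w_j\|^2\le\sum_j\|(p_+-u_j)w_j\|^2+8\sum_j\|w_j\|_4^4 .
\]
The last sum is again absorbed if $\epsilon_0$ is small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ident}]
By interpolation, $|\phi_k|^2$ is bounded in $L^1\cap L^3$ and converges to $|Q|^2$ in $L^3_{\rm loc}$. The kernel defining $A[\phi_k]$ lies in $L^{3/2}_{\rm loc}$, and the charge at distance more than $R$ from a point contributes $O(R^{-1})$ there. So $A[\phi_k]$ is bounded and converges locally uniformly to $A[Q]$.

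It follows that $w_k$ is bounded in $H^1$. A subsequence converges to some $w$, weakly in $H^1$ and strongly in $L^2_{\rm loc}$. With $p$ now defined by $A[Q]$, the limit satisfies $|w|=|Q|$ and $\bar w\,p_+w=2(\partial_+\Theta)|w|^2$. Since $w\ne0$ almost everywhere, we get $p_+(e^{-i\Theta}w)=0$. By \eqref{hol} and Weyl's lemma, $e^{\varphi}e^{-i\Theta}w$ is an entire function. It has the same modulus as the entire function $e^\varphi Q$, so the two differ by a constant of modulus one.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFS} W. K. Abou Salem, J. Fr\"ohlich and I. M. Sigal, \emph{Colliding solitons for the nonlinear Schr\"odinger equation}, Comm. Math. Phys. 291 (2009).

\bibitem{At} A. Ataei, \emph{A sharp condition on global wellposedness of Chern-Simons-Schr\"odinger equation}, arXiv:2405.07315.

\bibitem{ALN} A. Ataei, D. Lundholm and D.-T. Nguyen, \emph{A generalized Liouville equation and magnetic stability}, preprint (2024).

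\bibitem{Ba} V. Banica, \emph{Remarks on the blow-up for the Schr\"odinger equation with critical mass on a plane domain}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 3 (2004).

\bibitem{BBS} L. Berg\'e, A. de Bouard and J.-C. Saut, \emph{Blowing up time-dependent solutions of the planar, Chern-Simons gauged nonlinear Schr\"odinger equation}, Nonlinearity 8 (1995).

\bibitem{De} J. Derezi\'nski, \emph{Asymptotic completeness of long-range $N$-body quantum systems}, Ann. of Math. 138 (1993).

\bibitem{Do1} B. Dodson, \emph{A Liouville theorem for the Chern-Simons-Schr\"odinger equation}, arXiv:2302.12384.

\bibitem{Do2} B. Dodson, \emph{Rigidity for the non self-dual Chern-Simons-Schr\"odinger equation at the level of the soliton}, arXiv:2408.00128.

\bibitem{EW} V. Enss and R. Weder, \emph{The geometrical approach to multidimensional inverse scattering}, J. Math. Phys. 36 (1995).

\bibitem{GL} P. G\'erard and E. Lenzmann, \emph{The Calogero-Moser derivative nonlinear Schr\"odinger equation}, Comm. Pure Appl. Math. 77 (2024).

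\bibitem{HY} P. A. Horv\'athy and J.-C. Y\'era, \emph{Vortex solutions of the Liouville equation}, Lett. Math. Phys. 46 (1998).

\bibitem{HC} L. Hua and C. Chou, \emph{Dynamics of non-relativistic Chern-Simons solitons}, Phys. Lett. B 308 (1993).

\bibitem{Huh1} H. Huh, \emph{Blow-up solutions of the Chern-Simons-Schr\"odinger equations}, Nonlinearity 22 (2009).

\bibitem{Huh2} H. Huh, \emph{Energy solution to the Chern-Simons-Schr\"odinger equations}, Abstr. Appl. Anal. (2013).

\bibitem{JP1} R. Jackiw and S.-Y. Pi, \emph{Soliton solutions to the gauged nonlinear Schr\"odinger equation on the plane}, Phys. Rev. Lett. 64 (1990).

\bibitem{JP2} R. Jackiw and S.-Y. Pi, \emph{Classical and quantal nonrelativistic Chern-Simons theory}, Phys. Rev. D 42 (1990).

\bibitem{KK} K. Kim and S. Kwon, \emph{On pseudoconformal blow-up solutions to the self-dual Chern-Simons-Schr\"odinger equation: existence, uniqueness, and instability}, arXiv:1909.01055.

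\bibitem{KKO1} K. Kim, S. Kwon and S.-J. Oh, \emph{Blow-up dynamics for smooth finite energy radial data solutions to the self-dual Chern-Simons-Schr\"odinger equation}, arXiv:2010.03252.

\bibitem{KKO2} K. Kim, S. Kwon and S.-J. Oh, \emph{Soliton resolution for equivariant self-dual Chern-Simons-Schr\"odinger equation in weighted Sobolev class}, arXiv:2202.07314.

\bibitem{KMR} J. Krieger, Y. Martel and P. Rapha\"el, \emph{Two-soliton solutions to the three-dimensional gravitational Hartree equation}, Comm. Pure Appl. Math. 62 (2009).

\bibitem{LVW} D. Levi, L. Vinet and P. Winternitz, \emph{Symmetries and conditional symmetries of a nonrelativistic Chern-Simons system}, Ann. Physics 230 (1994).

\bibitem{LL} Z. Li and B. Liu, \emph{On threshold solutions of equivariant Chern-Simons-Schr\"odinger equation}, arXiv:2010.09045.

\bibitem{Lim} Z. M. Lim, \emph{Large data well-posedness in the energy space of the Chern-Simons-Schr\"odinger system}, J. Differential Equations 264 (2018); arXiv:1512.06605.

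\bibitem{LS} B. Liu and P. Smith, \emph{Global wellposedness of the equivariant Chern-Simons-Schr\"odinger equation}, Rev. Mat. Iberoam. 32 (2016).

\bibitem{LST} B. Liu, P. Smith and D. Tataru, \emph{Local wellposedness of Chern-Simons-Schr\"odinger}, Int. Math. Res. Not. (2014).

\bibitem{MM1} Y. Martel and F. Merle, \emph{Multi solitary waves for nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 23 (2006).

\bibitem{MM2} Y. Martel and F. Merle, \emph{Description of two soliton collision for the quartic gKdV equation}, Ann. of Math. 174 (2011).

\bibitem{MM3} Y. Martel and F. Merle, \emph{Inelasticity of soliton collisions for the 5D energy critical wave equation}, Invent. Math. 214 (2018).

\bibitem{Me} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990).

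\bibitem{Ni} F. Nicoleau, \emph{An inverse scattering problem with the Aharonov-Bohm effect}, J. Math. Phys. 41 (2000).

\bibitem{OP} S.-J. Oh and F. Pusateri, \emph{Decay and scattering for the Chern-Simons-Schr\"odinger equations}, Int. Math. Res. Not. (2015).

\end{thebibliography}

\end{document}
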